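\documentclass[10pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\U}{\mathrm U}
\newcommand{\Sy}{\mathrm S}
\newcommand{\del}{\partial}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title{Growth of quotients of the enveloping algebra of the positive Witt algebra}
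\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Gelfand-Kirillov dimension of every proper quotient $\U(W_+)/I$ of the enveloping algebra of the positive Witt algebra. It equals the dimension of the commutative algebra $\Sy(W_+)/\gr I$. Apart from a degenerate case of dimension at most one, it is also the largest $n$ for which the ordered monomials in $e_1,\dots,e_n$ are linearly independent modulo $I$. In particular it is an integer, and a relation of degree $n\ge2$ forces it to be at most $n-1$, which is optimal. We also show that $\U(W_+)/I$ has a rational Hilbert series. The dimension formulas and rationality hold for the full and the one-sided Witt algebra as well.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\kk$ of characteristic zero. The \emph{Witt algebra} $W$ has basis $\{e_n:n\in\ZZ\}$ and bracket
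\[[e_i,e_j]=(j-i)e_{i+j}.\]
The $e_n$ with $n\ge1$ span the \emph{positive Witt algebra} $W_+$, and those with $n\ge-1$ span the \emph{one-sided Witt algebra} $W_{\ge-1}$. Our purpose is to determine the growth of the proper quotients of $\U(W_+)$. The method also applies to the two larger algebras, so $\g$ will denote any one of the three. All ideals are two-sided.

The algebra $\U(W_+)$ is not noetherian \cite{SW}, and its Gelfand-Kirillov dimension (GK-dimension) is infinite. Petukhov and Sierra \cite{PS} conjectured that all its proper quotients have finite GK-dimension and that its ideals satisfy the ascending chain condition. They proved both statements for ideals generated by quadratic elements. Iyudu and Sierra \cite{IS} then proved finiteness for all proper quotients of $\U(W_+)$ and $\U(W)$. More recently, Pham \cite{Ph2} proved the chain condition for the images of his orbit homomorphisms, and Petukhov \cite{Pet} showed that each proper quotient of $\U(W)$ satisfies a weak standard identity. These results do not compute the GK-dimension of a general quotient, and as far as we know it has been open whether this dimension is an integer.

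Write $\gr I\subseteq\Sy(\g)$ for the associated graded ideal of $I$ with respect to the order (PBW) filtration, and $x_n$ for the symbol of $e_n$. Our main result is:

\begin{theorem}\label{A}
If $I$ is a nonzero proper ideal of $\U(\g)$, then
\[\GK\U(\g)/I=\GK\Sy(\g)/\gr I.\]
\end{theorem}

For $\g=W_+$ the right side is the Krull dimension of $\Sy(W_+)/\gr I$ \cite[Corollary~2.14]{PS}, and the theorem was obtained in \cite{PS} for graded $I$ with $\gr I$ radical. The difficulty in general is that $\Sy(\g)/\gr I$ need not be finitely generated, so its nilradical can carry growth that GK-dimension does not see. For arbitrary Poisson ideals this does happen: the quotient of $\Sy(W_+)$ by all the $x_ix_j$ has GK-dimension $0$ but linear growth in the degree grading.

Theorem~\ref{A} leads to an exact formula. Let $\nu(I)$ be the supremum of the $n\ge0$ for which the monomials $e_1^{a_1}\cdots e_n^{a_n}$ are linearly independent modulo $I$.

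\begin{theorem}\label{B}
If $I$ is a nonzero proper ideal of $\U(\g)$, then $\nu(I)$ is finite and
\[\GK\U(\g)/I=\nu(I),\]
except that the dimension may be $1$ when $\g=W_+$ and $\nu(I)=0$.
\end{theorem}

The exception occurs for $I=(e_1)$. We deduce the optimal form of the finiteness theorems of \cite{PS,IS}. Here $e_i$ has degree $i$.

\begin{corollary}\label{C}
Let $n\ge2$, and let $f\in\U(W_+)$ be a nonzero combination of ordered monomials in $e_1,\dots,e_n$; for example, $f$ may be any nonzero element of degree at most $n$. Then $\GK\U(W_+)/(f)\le n-1$. Equality holds for $f=e_n$.
\end{corollary}

We also describe the growth function itself. Give $e_n$ the \emph{weight} $w(e_n)=n$ if $\g=W_+$, and $w(e_n)=n+2$ if $\g=W_{\ge-1}$. If $\g=W$, put $w(e_n)=n+1$ for $n\ge0$ and $w(e_n)=-n$ for $n<0$. Let $F_n\subseteq\U(\g)$ be the span of the monomials of weight at most $n$.

\begin{theorem}\label{D}
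For every nonzero ideal $I$ of $\U(\g)$, the series
\[\sum_{n\ge0}\dim\frac{F_n+I}{F_{n-1}+I}\;q^n\]
is a rational function whose denominator is a product of factors $1-q^i$.
\end{theorem}

For a graded ideal of $\U(W_+)$ this is the usual Hilbert series of the quotient. The proof also gives the ascending chain condition on ideals, which we need for Theorem~\ref{A}.

Several of our tools come from earlier work. Feigin, Kanel-Belov and Khoroshkin \cite{FKK} proved that tensor products of density modules are noetherian and that their graded submodules have rational Hilbert series; see also \cite{SST}. This treats one symmetric power $\Sy^m(W_+)$ at a time. We take from \cite{FKK} the construction of multiplication operators, related to the differentiators of \cite{BF}, and the induction over hyperplanes. To treat all $m$ at once we run that induction relative to a Poisson prime, whose points satisfy a linear recurrence as in \cite{PS2}. We also use the orbit homomorphisms of Pham \cite{Ph1} and the discriminant ideals of Petukhov \cite{Pet}. The main new step towards Theorem~\ref{A} is to cover an ideal of $\U(\g)/I$ by a module over two rings of differential operators, one acting on each side. We bound its characteristic variety by a count like the one for the Steinberg variety.

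Section~\ref{sec:diff} constructs the operators that we need. In Section~\ref{sec:hilb} we prove Theorem~\ref{D}, and in Section~\ref{sec:gk} we prove Theorems~\ref{A} and~\ref{B} and derive their consequences.

\section{Differential operators}\label{sec:diff}

In this section we study how $\U=\U(\g)$ acts on modules that live on a configuration of finitely many points. Extending scalars affects none of our statements, so from now on $\kk$ is algebraically closed.

\subsection{Notation}
Put $\cO=\kk[t^{\pm1}]$ if $\g=W$, and $\cO=\kk[t]$ otherwise. Put $\zeta=t$ if $\g=W_+$, and $\zeta=1$ otherwise. We identify $\g$ with $\zeta^2\cO$, so that $e_n=t^{n+1}$ and $[f,g]=fg'-f'g$.

Let $O_j=\cO^{\otimes j}$, with variables $s_1,\dots,s_j$ and derivatives $\del_1,\dots,\del_j$, and set
\[\delta=\delta_j=\prod_i\zeta(s_i)\prod_{i<k}(s_i-s_k)^2,\qquad \theta_f=\sum_if(s_i)\del_i.\]
Each factor of $\delta$ generates an ideal stable under the $\theta_f$, $f\in\g$. For $\lambda\in\ZZ^j$, the \emph{tensor module} $T(\lambda)$ is $O_j$ with $f$ acting by $\theta_f+\sum_i\lambda_if'(s_i)$. Thus $\g^{\otimes j}$ is a submodule of $T(-1,\dots,-1)$, and we identify $\Sy^j(\g)$ with its symmetric elements.

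Let $\omega:\g^{\otimes j}\to\U$ be multiplication. It commutes with the adjoint action, and on symmetric tensors it gives the symmetrisation isomorphism $\Sy(\g)\to\U$. For $n\ge2$ put
\[\Omega_j(n)=\omega(\delta_j^nO_j).\]
This space is $\ad\g$-stable, and $\Omega_0(n)=\kk$. Exchanging two adjacent variables changes $\omega(\Phi)$ by a term that depends only on the first derivatives of $\Phi$ along the corresponding diagonal. Hence $\Omega_j(n)=\omega(\delta_j^nO_j^{S_j})$. In particular $\Omega_j(n)$ is stable under the antipode of $\U$.

\begin{lemma}\label{stable}
Let $F\supseteq\kk$ be a field and $0\ne p\in F[t]$. A nonzero ideal $\mf b$ of $(F\otimes O_j)^{S_j}$ that is stable under $\theta_f$ for all $f\in pF[t]$ contains a power of $\delta\prod_ip(s_i)$.
\end{lemma}
\begin{proof}
Invert $\delta\prod p(s_i)$ in $F\otimes O_j$. By Vandermonde's formula the $\del_i$ are then combinations of the $\theta_{pt^a}$, $0\le a<j$. So the extension of $\mf b$ is stable under all $\del_i$, and is the unit ideal. Clear denominators and average over $S_j$.
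\end{proof}

\subsection{Modules on $j$ points}
Fix $N\ge2$. Let $\mf a_0=\g/\zeta^N\cO$. For $1\le i\le j$ let $\mf a_i$ be a copy of the Lie algebra $t\kk[t]/t^N\kk[t]$, and let $\rho_{i,n}\in\mf a_i$ be the image of $t^n$. Put
\[\mf a=\mf a_0\oplus\dots\oplus\mf a_j,\qquad \cD_j=D(O_j[\delta^{-1}])\otimes\U(\mf a),\]
where $D(-)$ denotes differential operators. For $f\in\g$ let $\Psi_0(f)$ be its image in $\mf a_0$, and let
\[\Psi_i(f)=f(s_i)\del_i+\sum_{n\ge1}\frac{f^{(n)}(s_i)}{n!}\rho_{i,n}\qquad(1\le i\le j).\]
These are commuting Lie algebra homomorphisms (compare \cite{Ph1}), so their sum defines an algebra homomorphism $\Psi:\U\to\cD_j$. For example, $\U$ acts on $T(\lambda)[\delta^{-1}]$ through $\Psi$, with $N=2$ and $\rho_{i,1}=\lambda_i$.

Suppose that $\g$ acts by operators $L(f)$ on a module over a commutative ring. For $\varphi=\sum g_nt^{n+1}$ with coefficients in that ring we write $L(\varphi)=\sum g_nL(e_n)$, always with the coefficients on the left.

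\begin{definition}
A \emph{$j$-point module} is an $O_j$-module $X$ with an action $L$ of $\g$ such that $[L(f),g]=\theta_f(g)$ for $g\in O_j$, and such that for some $N\ge2$
\begin{equation}\label{local}
L(\varphi)=0\quad\text{for all }\varphi\in\Bigl(\zeta(t)\prod_i(t-s_i)\Bigr)^N(O_j\otimes\cO).
\end{equation}
\end{definition}

\begin{lemma}\label{jets}
If $X$ is a $j$-point module, then $X[\delta^{-1}]$ is a $\cD_j$-module on which $\U$ acts through $\Psi$. The $\del_i$ and the elements of $\mf a$ act by operators $L(\varphi)$ with $\varphi\in O_j[\delta^{-1}]\otimes\g$.
\end{lemma}
\begin{proof}
For such $\varphi,\psi$, regarded as functions of $t$, we have $[L(\varphi),g]=\sum_i\varphi(s_i)\del_ig$ and
\[[L(\varphi),L(\psi)]=L\Bigl(\varphi\psi'-\varphi'\psi+\sum_i\bigl(\varphi(s_i)\del_i\psi-\psi(s_i)\del_i\varphi\bigr)\Bigr),\]
where $\del_i$ acts on coefficients. Over $O_j[\delta^{-1}]$ the factors $\zeta(t)$, $t-s_i$ are pairwise comaximal. Choose $\varphi_{i,n}\equiv(t-s_i)^n$ modulo $(t-s_i)^{N+1}$ and $\varphi_f\equiv f$ modulo $\zeta^{N+1}$, each divisible by the $(N+1)$st powers of the other factors. Let $\del_i$, $\rho_{i,n}$ and $\Psi_0(f)$ act by $L(\varphi_{i,0})$, $L(\varphi_{i,n})$ and $L(\varphi_f)$. The two formulas and \eqref{local} give the relations of $\cD_j$, and Taylor's formula gives $L(f)=\Psi(f)$.
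\end{proof}

\subsection{Multiplication operators}
Let $\Phi\in\cO^{\otimes r}$, with variables $u_1,\dots,u_r$ divided into blocks. Call $\Phi$ \emph{separated} if it is divisible by every $\zeta(u_a)^{rN}$, and by $(u_a-u_b)^{rN}$ whenever $u_a,u_b$ lie in different blocks. For a map $\kappa:\{1,\dots,r\}\to\{0,\dots,j\}$, define $\Psi^\kappa$ by
\[\Psi^\kappa(f_1\otimes\dots\otimes f_r)=\Psi_{\kappa(1)}(f_1)\cdots\Psi_{\kappa(r)}(f_r),\]
so that $\Psi\omega=\sum_\kappa\Psi^\kappa$.

\begin{lemma}\label{sep}
Let $\Phi$ be separated. If there are more than $j$ blocks, then $\Psi\omega(\Phi)=0$. If there are $j$ blocks, the only $\kappa$ that contribute come from bijections between the blocks and $\{1,\dots,j\}$.
\end{lemma}
\begin{proof}
The element $\Psi^\kappa(\Phi)$ is a combination of derivatives of $\Phi$ of order less than $rN$, evaluated at $u_a=s_{\kappa(a)}$, where $s_0=0$. So it vanishes if $\kappa$ takes the value $0$, or takes the same value on two different blocks.
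\end{proof}

Let $E$ be a $\cD_j$-module. The \emph{type} $\tau_i$ of the $i$th point is the largest $n\ge1$ with $\rho_{i,n}E\ne0$, or $0$ if there is none. Put
\[c_i=\begin{cases}\del_i&\tau_i=0,\\ \rho_{i,1}(\rho_{i,1}-1)&\tau_i=1,\\ \rho_{i,\tau_i}^2&\tau_i\ge2,\end{cases}\qquad c=c_1\cdots c_j.\]
Let $\Gamma\subseteq S_j$ be the group of type-preserving permutations. For tensor modules the next lemma is due to \cite{FKK}.

\begin{lemma}\label{dense}
Let $C$ be a commutative $\kk$-algebra and $p\in C[t]$. There is $n$ such that, for every $\Gamma$-invariant $\phi\in(\delta\prod_ip(s_i))^n(C\otimes O_j)$, the operator $\phi c$ on $C\otimes E$ equals $\Psi\omega(\Phi)$ for some $\Phi$ with coefficients in $C$. Moreover $\Phi$ is separated with $j$ blocks, and is divisible by the product of the $p(u)$ over its variables $u$.
\end{lemma}
\begin{proof}
First consider one point. Writing $\rho_{i,0}=\del_i$, we have
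\[\Psi_i(f)\Psi_i(g)=\sum_{a,b\ge0}\frac{f^{(a)}(s_i)g^{(b)}(s_i)}{a!\,b!}\rho_{i,a}\rho_{i,b}+\sum_{b\ge0}\frac{f(s_i)g^{(b+1)}(s_i)}{b!}\rho_{i,b}.\]
Apply the corresponding linear map to $(u-v)^{2\tau}G(u,v)$, where $\tau\ge1$. On $E$ the result is zero if $\tau_i<\tau$. If $\tau_i=\tau$, it is $(-1)^\tau\binom{2\tau}{\tau}G(s_i,s_i)c_i$.

Now let the $i$th block be $\{u_i\}$ if $\tau_i=0$, and $\{u_i,v_i\}$ otherwise. Let $G_0$ be the product of the factors by which $\Phi$ is required to be divisible. At $u_i=v_i=s_i$ it divides a fixed power of $\delta\prod p(s_i)$. So for large $n$ some multiple $G$ of $G_0$ restricts there to $\phi$. Take $\Phi=G\prod_{\tau_i>0}(u_i-v_i)^{2\tau_i}$ and apply Lemma~\ref{sep}. A bijection outside $\Gamma$ sends some block to a point of smaller type, and contributes zero. Each element of $\Gamma$ contributes the same nonzero multiple of $\phi c$. Rescale $\Phi$.
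\end{proof}

For $\g=W$ the following is \cite[Proposition~1.2]{Pet}, and we follow that proof.

\begin{proposition}\label{disc}
Every nonzero ideal $I$ of $\U$ contains some $\Omega_m(n)$.
\end{proposition}
\begin{proof}
Write a nonzero element of $I$ as $\sum_{i\le m}\omega(\psi_i)$ with $\psi_i\in\Sy^i(\g)$ and $\psi_m\ne0$. Apply Lemma~\ref{dense} to $T(-1,\dots,-1)$ with $m$ points, where $c=2^m$. The resulting elements of $\U$ kill $\Sy^i(\g)$ for $i<m$, by Lemma~\ref{sep}. Their adjoint action therefore shows that $\omega(\phi\psi_m)\in I$ for all symmetric $\phi$ divisible by a fixed power of $\delta$. So the largest ideal of $O_m^{S_m}$ contained in $\{\psi\in\Sy^m(\g):\omega(\psi)\in I\}$ is nonzero. It is stable under the $\theta_f$, $f\in\g$, so it contains a power of $\delta$ by Lemma~\ref{stable}.
\end{proof}

\section{Hilbert series}\label{sec:hilb}

In this section we prove a finiteness theorem for equivariant modules over a symmetric algebra and then apply it to $\U(\g)$. In the first two subsections all tensor modules are those of $W_+$.

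\subsection{Hankel ideals}
Fix $b\ge2$ and let $\mf L=t^b\kk[t]\subseteq W_+$. Let $V$ be a finite direct sum of $\mf L$-modules $V_\alpha=t^{a_\alpha}\kk[t]\subseteq T(-1)$, and put $A=\Sy(V)$. Write $x_\alpha(g)\in A$ for the element given by $g\in V_\alpha$. The algebra $A$ is bigraded by \emph{order} and \emph{weight}: $x_\alpha(t^n)$ has order $1$ and a positive weight that differs from $n$ by a constant depending on $\alpha$. The variables $t$ and $s_i$ have order $0$ and weight $1$.

Let $\cT$ be the class of bigraded $\mf L$-modules with a finite filtration whose factors are subquotients of shifts of tensor modules. It is closed under subquotients, extensions and tensor products, and it contains each $\Sy^m(V)$.

Let $\mf h_r\subseteq A$ be generated by the $r\times r$ minors of the Hankel matrices $\bigl(x_\alpha(t^{a_\alpha+i+k})\bigr)_{i,k\ge0}$.

\begin{lemma}\label{hankel}
The ideal $\mf h_r$ is prime and $\mf L$-stable. Suppose that an ideal $K$ of $A$ has the following property: for each $\alpha$ there is $m$ such that $K\cap\Sy^m(V_\alpha)$ contains a nonzero homogeneous ideal of $\kk[s_1,\dots,s_m]^{S_m}$. Then $K\supseteq\mf h_r$ for large $r$.
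\end{lemma}
\begin{proof}
The minors of a given size of a finite generic Hankel matrix generate a prime ideal \cite[Proposition~4.3]{Eis}. Unions of chains of primes are prime, and so are sums of primes in disjoint sets of variables. Hence $\mf h_r$ is prime. As a symmetric polynomial, a minor is $(s_1\cdots s_r)^{a_\alpha}$ times a product of two alternants, up to a scalar. So the minors for $\alpha$ span the $\mf L$-stable space
\[(s_1\cdots s_r)^{a_\alpha}\Delta^2\,\kk[s_1,\dots,s_r]^{S_r},\]
where $\Delta$ is the Vandermonde determinant.

The last assertion is a form of a lemma of Nagpal and Snowden \cite{NS}. Let $g\ne0$ be a homogeneous element of the given ideal. Averaging first over $S_m$ shows that $K$ contains the $S_r$-average of $gh$ for all $h\in V_\alpha^{\otimes r}$. The coinvariant algebra of $S_r$ has a basis of monomials $\prod s_i^{n_i}$ with $n_i\le r-i$, so $g$ is nonzero in it for large $r$. By Poincar\'e duality in that algebra, some $gh_0$ has antisymmetrisation $\Delta$. Take $h=h_0\Delta(s_1\cdots s_r)^{a_\alpha}\phi$, with $\phi$ any symmetric polynomial.
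\end{proof}

\begin{lemma}\label{model}
Let $\mf p$ be a bigraded $\mf L$-stable prime of $A$ containing some $\mf h_r$, and let $F$ be the fraction field of $A/\mf p$. There are a bigraded $\mf L$-stable algebra $C$ with $A/\mf p\subseteq C\subseteq F$ and a monic homogeneous $D\in C[t]$ such that:
\begin{itemize}
\item[(a)] $C$ is generated by finitely many homogeneous elements of positive weight. It is generated over $A$ by its part of order $0$, and each of its order components lies in $\cT$.
\item[(b)] $hC\subseteq A/\mf p$ for some nonzero $h\in C$.
\item[(c)] $L(f)D+fD'\in D\,C[t]$ for $f\in\mf L$, where $L(f)$ acts on the coefficients of $D$.
\item[(d)] $L(\varphi)C=0$ for $\varphi\in t^bD^2C[t]$.
\end{itemize}
\end{lemma}
\begin{proof}
Extend $x_\alpha$ to an $F$-linear map $\chi_\alpha:t^{a_\alpha}F[t]\to F$. The form $(g_1,g_2)\mapsto\chi_\alpha(t^{a_\alpha}g_1g_2)$ on $F[t]$ has finite rank $r_\alpha$, and its radical is an ideal. Let $D_\alpha$ be the monic generator of the radical. It has degree $r_\alpha$ and is homogeneous of order $0$. Let $C$ be generated over $A/\mf p$ by the coefficients of the $D_\alpha$, and put $D=\prod D_\alpha$. The recurrence $\chi_\alpha(gD_\alpha)=0$, $g\in V_\alpha$, shows that $C$ is finitely generated.

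Applying $f\in\mf L$ to this recurrence gives $\chi_\alpha\bigl(g(L(f)D_\alpha+fD_\alpha')\bigr)=0$ for all $g\in V_\alpha$. Hence
\[L(f)D_\alpha=-(fD_\alpha'\bmod D_\alpha).\]
This gives (c), and shows that $L(\varphi)$ kills the coefficients of $D_\alpha$ when $D_\alpha$ divides $\varphi$. For $\varphi$ as in (d) we also have $L(\varphi)x_\alpha(g)=\chi_\alpha([\varphi,g])=0$, which proves (d). The displayed formula is the one by which $\theta_f$ acts on the coefficients of $\prod_{i\le r_\alpha}(t-s_i)$. So $C$ is an equivariant quotient of $A\otimes\bigotimes_\alpha\kk[s_1,\dots,s_{r_\alpha}]^{S_{r_\alpha}}$, and (a) follows.

The leading $r_\alpha\times r_\alpha$ Hankel minor $h_\alpha$ is nonzero in $F$, because the form is nondegenerate on $F[t]/(D_\alpha)$. Changing its rows multiplies $h_\alpha$ by a Schur function of the roots of $D_\alpha$, and all Schur functions occur. So $h_\alpha$ times any polynomial in the coefficients of $D_\alpha$ lies in $A/\mf p$. Take $h=\prod h_\alpha$.
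\end{proof}

\subsection{Equivariant modules}
In this subsection a \emph{module} is a bigraded $A$-module with a compatible action of $\mf L$, and submodules are bigraded and $\mf L$-stable. A module is \emph{good} if it satisfies the ascending chain condition and each submodule has Hilbert series (by weight) in $\ZZ[q^{\pm1},(1-q^i)^{-1}:i\ge1]$. Good modules are closed under subquotients and extensions.

\begin{theorem}\label{good}
If $\mf p$ is as in Lemma~\ref{model} and $E\in\cT$, then $(A/\mf p)\otimes E$ is good.
\end{theorem}
\begin{proof}
We induct on the transcendence degree of $F$, which is finite. Call a module $M$ \emph{local} if its $A$-action extends to an equivariant, finitely generated, bigraded $C$-module structure, its order components lie in $\cT$, and $L(\varphi)M=0$ for all $\varphi\in pC[t]$, where $p$ is some power of $tD$. We always take this power large enough that $t^bD^2$ divides $p$. Since $C$ is local, it suffices to show that
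\[B=M\otimes T(\lambda)\]
is good for all local $M$ and all $\lambda\in\ZZ^l$. We do this by a second induction, on $l$.

Put $\Lambda=C\otimes\kk[s_1,\dots,s_l]^{S_l}$. Submodules of $B$ that are stable under $\Lambda$ are finitely generated over $\Lambda$, so their Hilbert series have the required form.

\smallskip
\emph{Step 1: a quotient $Q$ of two $\Lambda$-stable submodules of $B$ is good if it is killed by a nonzero element of $C$.}
The annihilator of $Q$ in $C$ is bigraded and $\mf L$-stable, and so are its minimal primes \cite[Lemma~3.3.3]{Dix}. A product of these primes kills $Q$, so we may assume that one of them does. Its preimage $\mf q$ in $A$ contains $\mf p$, and $A/\mf q$ has smaller transcendence degree. Now $\Lambda$ is generated over $A$ in order $0$, so $Q$ is generated over $A$ by finitely many order components. Thus $Q$ is a quotient of $(A/\mf q)\otimes E'$ with $E'\in\cT$, and the first induction applies.

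\smallskip
\emph{Step 2: put $y_i=s_iD(s_i)$, $y_{ik}=s_i-s_k$ and $\Theta=\prod_iy_i\prod_{i<k}y_{ik}^2$. Then $B/\Theta^nB$ is good for all $n$.}
By Lemma~\ref{model}(c), each of these elements $y$ generates an $\mf L$-stable ideal. Each acts injectively on $B$ and on $B/y'B$ for $y'\ne y$, since there it is, up to sign, monic in a free variable. Hence $\bigcap_yy^{2n}B\subseteq\Theta^nB$, and it suffices to treat the modules $B/y^nB$.

The module $B/y_i^nB$ is the tensor product of the local module $(M\otimes T(\lambda_i))/(y_i^n)$ with a tensor module in $l-1$ variables. The module $y_{ik}^aB/y_{ik}^{a+1}B$ is a shift of $M\otimes T(\lambda')$, where $\lambda'$ is obtained by replacing $\lambda_i,\lambda_k$ by the single entry $\lambda_i+\lambda_k+a$. In both cases the second induction applies.

\smallskip
\emph{Step 3: reductions.}
By Step 1 and induction on the rank of $M$ over $C$, we may assume that $M$ is torsion-free and that all its nonzero $C$-stable submodules have full rank. Differentiation is a surjective map of modules $T(0)\to T(1)$, so we may assume that no $\lambda_i$ equals $1$. Let $G\subseteq S_l$ be the stabiliser of $\lambda$. It acts on $B$ by automorphisms, so it suffices to treat $\epsilon B$, where $\epsilon\in\kk G$ is a primitive idempotent.

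\smallskip
\emph{Step 4: if $Z_0$ is a nonzero $\Lambda$-stable submodule of $\epsilon B$, then $\epsilon B/Z_0$ is good.}
Put $\LL=F(s_1,\dots,s_l)$, $\LL_0=\LL^{S_l}$ and $M_F=M\otimes_CF$. Consider $H=\LL_0Z_0\subseteq M_F\otimes_F\epsilon\LL$. For $\varphi\in p\LL_0[t]$ the operator $L(\varphi)$ preserves $H$ and acts as $\sum_i(\varphi(s_i)\del_i+\lambda_i\varphi'(s_i))$. By Hermite interpolation with symmetric data, $H$ is stable under $\sum_i\lambda_is_i^a$ and $\sum_is_i^a\del_i$ for all $a\ge0$. The functions $\sum_i\lambda_is_i^a$ generate $\LL^G$ over $\LL_0$, so $H$ is an $\LL^G$-subspace.

By Galois theory $\epsilon\LL\otimes_{\LL^G}\LL\cong R\otimes\LL$ for a simple $G$-module $R$, with invariant derivations acting on the right side through $\LL$. Thus $H\otimes_{\LL^G}\LL$ is a $G$-stable subspace of $(M_F\otimes R)\otimes_F\LL$ preserved by all $\del_i$. It is therefore spanned by a $G$-stable $F$-subspace of $M_F\otimes R$, which must have the form $M_1\otimes R$. Taking invariants gives $H=M_1\otimes_F\epsilon\LL$.

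Now $H\cap\epsilon B=(M_1\cap M)\otimes\epsilon T(\lambda)$ is the preimage of the $\Lambda$-torsion of $\epsilon B/Z_0$, so it is bigraded and $\mf L$-stable. By Step 3, $M_1=M_F$. Hence $\epsilon B/Z_0$ has a nonzero, $\mf L$-stable annihilator in $\Lambda$. By Lemma~\ref{stable} this annihilator contains $a\Theta^n$ for some $0\ne a\in C$ and some $n$. Steps 1 and 2 show that $\Theta^n(\epsilon B/Z_0)$ and the corresponding quotient are good.

\smallskip
\emph{Step 5: conclusion.}
Put $\del=\prod_{\lambda_i=0}\del_i$. Its kernel on $B$ is a finite sum of modules $M\otimes T(\lambda')$ with $l-1$ variables, so it is good. Let $Z\subseteq\epsilon B$ be a submodule with $\del Z\ne0$, and put
\[Z_0=\{z\in Z:\Lambda z\subseteq Z\}.\]
This is a $\Lambda$-stable submodule. We claim that it is nonzero.

The operators $L(\varphi)$ with $\varphi\in pC[t]$ commute with $C$ and act on $B$ as $\Psi(\varphi)$. As no $\lambda_i$ is $1$, the operator $c$ for $T(\lambda)$ is a nonzero multiple of $\del$. So by Lemma~\ref{dense} there is $n$ such that each element of $\Lambda\Theta^n\del$ acts as a $C$-linear combination of products of elements of $\mf L$. After multiplication by the element $h$ of Lemma~\ref{model}(b), such an operator preserves $Z$. Hence $Z_0\supseteq h\Theta^n\del Z\ne0$.

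Thus every submodule of $\epsilon B$ either lies in the good module $\ker\del$, or contains a submodule $Z_0$ such that $\epsilon B/Z_0$ is good and $Z_0$ has a Hilbert series of the required form. Both conditions in the definition of a good module follow.
\end{proof}

Taking $\mf p$ to be the augmentation ideal, we recover the fact, proved in \cite{FKK}, that every $E\in\cT$ is noetherian over $\mf L$. In particular
\begin{equation}\label{coinv}
\dim E/\mf LE<\infty\qquad\text{for all }E\in\cT\text{ and all }b\ge2.
\end{equation}

\subsection{Consequences for quotients of $\U(\g)$}
The weights of the introduction satisfy $w(e_{i+k})\le w(e_k)+|i|$ and $|i|\le w(e_i)\le|i|+2$. Filter $\U$ lexicographically by weight and then by order. The associated graded ring is $\Sy(\g)$. For a subspace $E\subseteq\U$, write $\ini E$ for the span of the initial forms of its elements.

For $n\ge1$ the operator $\ad e_n$ raises weight by at most $n$, and so induces a derivation $d_n^+$ of $\Sy(\g)$ of weight $n$. If $\g\ne W$, this is the usual adjoint action, and we set $d_n^-=0$. If $\g=W$, then $d_n^+$ acts in the usual way on the $x_k$ with $k\ge0$ and kills the others. In that case $\ad e_{-n}$ likewise induces a derivation $d_n^-$, which acts in the usual way on the $x_k$ with $k<0$ and kills the others.

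The rule $e_n\mapsto d_n^+-d_n^-$ defines an action of $W_+$. It identifies $\Sy(\g)$ with an algebra $A=\Sy(V)$ as above, where $V$ is $t^2\kk[t]$, $\kk[t]$ or $t\kk[t]\oplus t^2\kk[t]$ for $\g=W_+$, $W_{\ge-1}$ or $W$ respectively. If $E$ is $\ad\g$-stable, then $\ini E$ is stable under all $d_n^\pm$.

\begin{theorem}\label{hilb}
If $I$ is a nonzero ideal of $\U$, then $A/\ini I$ is good for $\mf L=W_+$. Consequently Theorem~\ref{D} holds, and $\U$ satisfies the ascending chain condition on ideals.
\end{theorem}
\begin{proof}
By Proposition~\ref{disc}, $I\supseteq\Omega_m(n)$. If $\psi\in\Sy^m(W_+)$ is homogeneous, then $\omega(\psi)$ has initial form $\psi$. So $\ini I$ satisfies the hypothesis of Lemma~\ref{hankel} for the first summand of $V$. When $\g=W$, the same holds for the second summand, because the automorphism $e_k\mapsto-e_{-k}$ preserves $\Omega_m(n)$. Thus $A/\ini I$ is a quotient of some $A/\mf h_r$, which is good by Theorem~\ref{good}. The series in Theorem~\ref{D} is the Hilbert series of $A/\ini I$. Finally, $I\mapsto\ini I$ preserves strict inclusions.
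\end{proof}

\begin{corollary}\label{exact}
Let $I\subsetneq I'$ be nonzero ideals of $\U$. Then
\[\GK\U/I\le\max\{\GK\U/I',\ \GK I'/I\},\]
where $I'/I$ is regarded as a module over $\U\otimes\U^{\rm op}$.
\end{corollary}
\begin{proof}
Let $E$ be spanned by $1$ and the $e_i\in\g$ with $|i|\le2$. Then $F_n\subseteq E^n\subseteq F_{4n}$, so the $F_n$ compute GK-dimension. Choose $u_1,\dots,u_r\in I'$ whose initial forms generate $\ini I'/\ini I$ under $A$ and $W_+$. Lift monomials of $A$ to $\U$, and lift $d_k^\pm$ to $\ad e_{\pm k}$. Induction along the filtration then gives
\[I'\cap F_n\subseteq I+\sum_iF_{3n}u_iF_{3n}.\]
So the growth of $(I'\cap F_n)/(I\cap F_n)$ is bounded by that of the bimodule $I'/I$, and the result follows.
\end{proof}

\section{Gelfand-Kirillov dimension}\label{sec:gk}

Write $g(I)=\GK\Sy(\g)/\gr I$. Most of this section is devoted to the following result, from which Theorem~\ref{A} will follow by noetherian induction.

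\begin{proposition}\label{key}
If $I$ is a nonzero proper ideal of $\U$, then $\U/I$ has a nonzero ideal whose GK-dimension as a bimodule is at most $g(I)$.
\end{proposition}

\subsection{Covers}
On $\U/I$ put $L(f)m=fm$ and $L'(f)m=-mf$ for $f\in\g$. These are commuting left actions, and $L+L'=\ad$. The action $L$ is killed by $I$, and $L'$ is killed by the image of $I$ under the antipode. That ideal has the same associated graded ideal as $I$, so all our arguments are symmetric in $L$ and $L'$.

For a nonzero ideal $M$ of $\U/I$, let $j$ be least such that $L(\Omega_{j+1}(n))M=0$ for some $n$. It exists by Proposition~\ref{disc}. Define $j'$ in the same way from $L'$. Choose $M$ with $(j,j')$ lexicographically minimal. Then
\begin{equation}\label{width}
L(\Omega_j(n))M_1\ne0\quad\text{and}\quad L'(\Omega_{j'}(n))M_1\ne0
\end{equation}
for every nonzero ideal $M_1\subseteq M$ and every $n$. Both spaces are again ideals, since the $\Omega$'s are $\ad\g$-stable.

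Put $O=O_j$ and $\delta=\delta_j$. Let $O'$ be $O_{j'}$ in variables $s_i'$, with $\delta'=\delta_{j'}$, and put $P=O\otimes O'$.

\begin{definition}
A \emph{cover} is a $P$-module $X$ with commuting actions $L,L'$ of $\g$, together with a nonzero map $\pi:X\to M$ respecting both actions, such that:
\begin{itemize}
\item[(C1)] $(X,L)$ is a $j$-point module over $O$, and $L$ commutes with $O'$; likewise $(X,L')$ is a $j'$-point module over $O'$, and $L'$ commutes with $O$.
\item[(C2)] $X$ has an exhaustive filtration $X_0\subseteq X_1\subseteq\cdots$ by $P$-submodules stable under $L+L'$, such that $L(\g)X_i\subseteq X_{i+1}$ and $\gr X$ is finitely generated over $P\otimes\Sy(\g)$.
\end{itemize}
The cover is \emph{reduced} if $\ker\pi$ contains no nonzero $P$-submodule.
\end{definition}

A \emph{submodule} of $X$ means one stable under $P$, $L$ and $L'$. By \eqref{local}, $P\otimes\Sy(\g)$ acts on $\gr X$ through a finitely generated algebra. So (C1) and (C2) pass to submodules as well as to quotients and finite direct sums. By the Leibniz rule, the largest $P$-submodule of $\ker\pi$ is stable under $L$ and $L'$. Hence every cover has a reduced quotient. A nonzero submodule of a reduced cover is a reduced cover.

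\begin{lemma}\label{exist}
A reduced cover exists.
\end{lemma}
\begin{proof}
For large $n$ put $T=\delta^nO\subseteq\g^{\otimes j}$ and $T'=\delta'^nO'\subseteq\g^{\otimes j'}$. On $T\otimes T'\otimes M$, let $L$ act diagonally on $T$ and $M$, and let $L'$ act diagonally on $T'$ and $M$. Define
\[\pi(\tau\otimes\tau'\otimes m)=L(\omega(\tau))\,L'(\omega(\tau'))\,m.\]
This map respects both actions, and it is nonzero by \eqref{width}. Let $X$ be the quotient by the largest $P$-submodule of $\ker\pi$.

Let $\varphi$ be as in \eqref{local} with $N=2n$. Then $L(\varphi)$ kills $T$, so
\[\pi L(\varphi)(\tau\otimes\tau'\otimes m)=L(\omega(\tau\varphi))L'(\omega(\tau'))m=0,\]
because $\tau\varphi\in\delta_{j+1}^nO_{j+1}$. The images of these $L(\varphi)$ span a $P$-submodule, so they vanish in $X$. The same holds for $L'$, which proves (C1).

Write $M=I'/I$, and let $E$ consist of the elements of $I'$ of order at most $r$. For large $r$ we have $I'=\U E$, by Theorem~\ref{hilb} and the $\ad\g$-stability of $E$. Let $X_0$ be the image of $T\otimes T'\otimes E\cong P\otimes E$, and put $X_{i+1}=X_i+L(\g)X_i$. For (C2) it remains to show that $X_0$ is finitely generated over $P$.

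Put $p=\bigl(\zeta\prod(t-s_i)\prod(t-s_i')\bigr)^N$. If $\varphi=\sum g_kt^{k+1}$ is a multiple of $p$, then $(L+L')(\varphi)$ kills $X$, $T$ and $T'$. So $\sum g_k\otimes[e_k,u]$ maps to zero in $X_0$ for all $u\in E$. Take $\varphi=t^ap$ with $a\gg0$. As $p$ is monic, the leading part of this relation with respect to the filtration of $E$ is $d_k^+(\ini u)$, where $k=a+\deg p-1$. If $\g=W$, then $p(0)$ is a unit of $P$, and $a\ll0$ similarly gives $d_k^-(\ini u)$ for all large $k$. By induction along the filtration, $X_0$ is therefore generated by lifts of a basis of $\ini E/\mf L\ini E$, where $\mf L=t^b\kk[t]$ with $b$ large. Since $\ini E\subseteq\bigoplus_{i\le r}\Sy^i(V)$ lies in $\cT$, this basis is finite by \eqref{coinv}.
\end{proof}

\begin{lemma}\label{tf}
The elements $\delta$ and $\delta'$ act injectively on a reduced cover $X$.
\end{lemma}
\begin{proof}
Suppose that $\delta$ does not. The kernel of each linear factor of $\delta$ is a submodule. So there is a nonzero submodule $Z$ on which each factor is zero or injective, and at least one is zero. After the vanishing forms are set equal to zero, $Z$ is a $k$-point module for some $k<j$, and $\delta_k$ acts injectively on it. By Lemmas~\ref{jets} and~\ref{sep}, $L(\Omega_j(n))Z=0$ for large $n$. This contradicts \eqref{width} for the nonzero ideal $\pi(Z)$.
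\end{proof}

\subsection{Annihilators}
A cover need not be killed by $I$, since $\pi$ may have a large kernel. We now find one that is.

By Lemmas~\ref{jets} and~\ref{tf}, a reduced cover $X$ embeds in the $\cD_j$-module $X[\delta^{-1}]$. Define the \emph{height} of its $i$th point to be $0$ if $\tau_i=0$, to be $1$ if $\tau_i=1$ and $\rho_{i,1}$ acts as the identity, and to be $\tau_i+1$ otherwise. Define the heights of the points $s_i'$ in the same way. Heights do not increase on passing to subquotients. From now on $X$ is a reduced cover for which the sum of all $j+j'$ heights is minimal.

\begin{lemma}\label{pure}
No point has height $1$. If $\tau_i\ge1$, then $c_i$ acts injectively on $X[\delta^{-1}]$.
\end{lemma}
\begin{proof}
Suppose first that the $i$th point has height at least $2$ and that $c_i$ is not injective. If $\tau_i\ge2$, then $\rho_{i,\tau_i}$ has a nonzero kernel. If $\tau_i=1$, then $\rho_{i,1}$ or $\rho_{i,1}-1$ has a nonzero kernel. In each case the operator is normal in the image of $\cD_j$ and commutes with $O'$ and $L'$. So its kernel meets $X$ in a reduced cover of smaller total height, a contradiction.

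Now suppose that the $i$th point has height $1$. Then $\Psi_i(f)=\del_i\circ f(s_i)$ on $X[\delta^{-1}]$. Define a new action by $L^\flat(f)=L(f)-f'(s_i)$. It still satisfies (C1) and (C2), it gives the $i$th point height $0$, and it leaves the other heights unchanged. Moreover
\[\del_iL^\flat(f)=L(f)\del_i.\]
By Lemma~\ref{jets}, any fixed element of $\cD_j$ maps $X$ into $\delta^{-a}X$ for some $a$. Choose $m$ with $\del_i(\delta^mX)\subseteq X$. Then $\pi\del_i:\delta^mX\to M$ respects the actions $(L^\flat,L')$.

This map is nonzero. Indeed, by Lemma~\ref{sep}, for $\Phi\in\delta^nO$ with $n$ large the operator $L(\omega(\Phi))$ is $\del_i$ composed with a sum of terms $\phi\eta$. Here $\eta$ lies in a fixed finite subset of $\cD_j$, and $\phi$ is a derivative of $\Phi$ of bounded order, with its variables permuted. So $L(\Omega_j(n))X\subseteq\del_i(\delta^mX)$ for large $n$, while $\pi(L(\Omega_j(n))X)\ne0$ by \eqref{width}. The reduced quotient of $(\delta^mX,\pi\del_i)$ thus has smaller total height, a contradiction.
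\end{proof}

\begin{proposition}\label{ann}
The annihilator of $X[\delta^{-1}]$ in $\cD_j$ is $D(O[\delta^{-1}])\otimes Q$ for a proper ideal $Q$ of $\U(\mf a)$, and it contains $\Psi(I)$.
\end{proposition}
\begin{proof}
The algebra $D(O[\delta^{-1}])$ is simple with centre $\kk$, which gives the first statement.

Let $\Gamma$ be the group of type-preserving permutations. For $\gamma\in\Gamma$, let $X^\gamma$ be $X$ with the action of $O$ twisted by $\gamma$. Let $Z$ be the reduced quotient of $\bigoplus_\gamma X^\gamma$, where the map to $M$ is $\pi$ on each summand. Then $\Gamma$ acts on $Z$ semilinearly over $O$, commuting with $O'$, $L$ and $L'$, and $\pi$ is $\Gamma$-invariant. Since $X$ is reduced it embeds in $Z$, so $X$ and $Z$ have the same types.

Let $z\in L(I)Z^\Gamma$. Then $z$ is invariant and $\pi(L(\U)z)=0$. By Lemma~\ref{dense} there is $n$ such that $\phi\delta^ncz\in L(\U)z$ for all $\phi\in O^\Gamma$. In particular $z_0=\delta^ncz$ lies in $Z^\Gamma$. If $\phi\in O$ has $\Gamma$-average $\bar\phi$, then
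\[\pi(\phi z_0)=\pi(\bar\phi z_0)=0.\]
As $L(I)Z^\Gamma$ is stable under $O'$, it follows that $Pz_0\subseteq\ker\pi$. Hence $z_0=0$. We have shown that $c\Psi(I)$ lies in the left ideal
\[J=\{\eta\in\cD_j:\eta Z^\Gamma=0\}.\]

The set $J$ is closed under commutators with the elementary symmetric functions of the $s_i$, which are \'etale coordinates on $\Spec O[\delta^{-1}]$. By Taylor's formula, for $\eta\in J$ and $\phi\in O[\delta^{-1}]$, the product $\eta\phi$ is a left $O[\delta^{-1}]$-combination of $\eta$ and its iterated commutators with these coordinates. So $\eta\phi\in J$. Since $\Gamma$ acts freely on $\Spec O[\delta^{-1}]$, the module $Z[\delta^{-1}]$ is generated over $O[\delta^{-1}]$ by $Z^\Gamma$. Therefore $c\Psi(I)$ kills $Z[\delta^{-1}]$, and hence kills $X[\delta^{-1}]$.

By Lemma~\ref{pure} we may cancel the $c_i$ with $\tau_i\ge1$. The remaining factors $\del_i$ are not zero divisors in $D(O[\delta^{-1}])\otimes\U(\mf a)/Q$, so they may be cancelled too.
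\end{proof}

\subsection{Characteristic varieties}
We use the following theorem of McConnell and Stafford \cite{MS}. Let $R$ be a filtered $\kk$-algebra with $\gr R$ commutative and finitely generated; the terms of the filtration may be infinite-dimensional. Then the GK-dimension of an $R$-module with a good filtration is the dimension of the support of its associated graded module.

\begin{proof}[Proof of Proposition~\ref{key}]
Filter $\cD_j$ by order. Let $\mathcal V\subseteq\mf a^*$ be the zero set of $\gr Q$, let $d=\dim\mathcal V$, and put
\[Y=T^*\Spec O[\delta^{-1}]\times\mathcal V,\qquad\dim Y=2j+d.\]
Write points of $Y$ as $y=(s,\xi,\eta)$. The symbol of $\Psi$ is the map $\mu:Y\to\g^*$ given by
\[\mu(y)(f)=\eta(\Psi_0(f))+\sum_{i=1}^j\Bigl(\xi_if(s_i)+\sum_{n\ge1}\eta(\rho_{i,n})\frac{f^{(n)}(s_i)}{n!}\Bigr).\]
Define $Y'$, $d'$ and $\mu'$ in the same way from $L'$. By noetherianity, finitely many coordinates on $\g^*$ suffice to define the equations $\mu(y_1)=\mu(y_2)$ and $\mu(y)=-\mu'(y')$. So the usual results on dimensions of fibres apply.

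Call an index $i\ge1$ \emph{idle} at $y$ if $\xi_i=0$ and $\eta|_{\mf a_i}=0$. Jets at distinct points are independent. Hence $\mu(y)$ determines $\eta|_{\mf a_0}$ and, up to order, the data $(s_i,\xi_i,\eta|_{\mf a_i})$ for the indices that are not idle. In particular, $\mu$ has finite fibres on the dense open set where all $\xi_i\ne0$. By Proposition~\ref{ann}, $\gr I$ vanishes on $\mu(Y)$. Applying the same argument to $L'$, we get
\begin{equation}\label{lower}
2j+d\le g(I),\qquad 2j'+d'\le g(I).
\end{equation}

Let $\widetilde X=X[(\delta\delta')^{-1}]$, a module over $\cD_j\otimes\cD_{j'}$. By Lemma~\ref{jets}, the filtration in (C2) localises to a good filtration of $\widetilde X$. Its terms are stable under $L+L'$, so $\gr\widetilde X$ is supported on
\[\Sigma=\{(y,y')\in Y\times Y':\mu(y)+\mu'(y')=0\}.\]

Consider the stratum of $\Sigma$ on which $y$ and $y'$ have prescribed sets of idle indices, of sizes $l$ and $l'$. Forget the positions of the idle points. This map has fibres of dimension at most $l+l'$. Its image lies in a product of two varieties of dimensions at most $2(j-l)+d$ and $2(j'-l')+d'$. On the image both projections have finite fibres, by the previous description of $\mu$ and $\mu'$. The minimum of two numbers is at most their mean, so the stratum has dimension at most
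\[l+l'+\frac{2(j-l)+d+2(j'-l')+d'}{2}=\frac{(2j+d)+(2j'+d')}{2}.\]
By \eqref{lower}, $\dim\Sigma\le g(I)$, and thus $\GK\widetilde X\le g(I)$. Finally, $X$ embeds in $\widetilde X$ by Lemma~\ref{tf}, and $\U\otimes\U$ acts on it through $\cD_j\otimes\cD_{j'}$. So the nonzero ideal $\pi(X)$ has GK-dimension at most $g(I)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{A}]
If $x_{i_1},\dots,x_{i_n}$ are algebraically independent modulo $\gr I$, then the ordered monomials in $e_{i_1},\dots,e_{i_n}$ are linearly independent modulo $I$. Hence $\GK\U/I\ge g(I)$.

Suppose that the inequality is strict for some nonzero proper $I$. By Theorem~\ref{hilb} we may choose $I$ maximal with this property. Proposition~\ref{key} gives an ideal $I'\supsetneq I$ with $\GK I'/I\le g(I)$. Either $I'=\U$, or $\GK\U/I'=g(I')\le g(I)$. In both cases Corollary~\ref{exact} gives $\GK\U/I\le g(I)$, a contradiction.
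\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\nu=\nu(I)$. Clearly $\nu\le\GK\U/I$, which is finite by Theorem~\ref{D}. By Theorem~\ref{A} it suffices to bound the transcendence degree of the fraction field $F$ of $\Sy(\g)/\mf p$, for each minimal prime $\mf p$ over $\gr I$. Such a prime is Poisson \cite[Lemma~2.8]{PS}, so $\g$ acts on $F$ by derivations. We argue as in \cite[Section~2]{PS}.

A relation among the ordered monomials in $e_1,\dots,e_{\nu+1}$ has its symbol in $\kk[x_1,\dots,x_{\nu+1}]$. So there is a least $n\le\nu+1$ such that $x_n$ lies in the algebraic closure $F_0$ of $\kk(x_1,\dots,x_{n-1})$ in $F$. If $n\ge2$, the derivation $e_1:x_k\mapsto(k-1)x_{k+1}$ preserves $F_0$, and so $x_k\in F_0$ for all $k\ge1$. If $n=1$, then $x_1\in\kk$, and applying the $e_k$ gives $x_k=0$ for $k\ge3$. This proves the theorem for $\g=W_+$.

Let $\g\ne W_+$. If $n=1$, applying $e_{-1}$ to $x_3$ gives $x_2=0$. So in all cases $x_k\in F_0$ for $k\ge1$. Choose $0\ne f\in\mf p\cap\kk[x_1,x_2,\dots]$ of least order, and let $x_a$ be its variable of smallest index. Then $\del f/\del x_a\notin\mf p$. Given $i\le0$ with $e_i\in\g$, apply to $f$ the operator $\ad e_{i-a}$ if $\g=W$, or $(\ad e_{-1})^{a-i}$ if $\g=W_{\ge-1}$. The result is a nonzero multiple of $x_i\,\del f/\del x_a$ plus a polynomial in the $x_k$ with $k>i$. By descending induction $x_i\in F_0$. Hence $F=F_0$ has transcendence degree $n-1\le\nu$.
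\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
We may assume that $(f)$ is proper. Then $\nu((f))\le n-1$, and Theorem~\ref{B} gives the bound. The Lie ideal generated by $e_n$ is spanned by the $e_k$ with $k\ge n$. So $\U(W_+)/(e_n)$ is the enveloping algebra of a Lie algebra of dimension $n-1$.
\end{proof}

We end by showing that the dimension of a quotient is determined by its prime quotients.

\begin{corollary}
If $I$ and $J$ are nonzero proper ideals of $\U(\g)$, then
\[\GK\U(\g)/IJ=\max\{\GK\U(\g)/I,\ \GK\U(\g)/J\}.\]
Consequently $\GK\U(\g)/I$ is the maximum of $\GK\U(\g)/\mf P$ over the primes $\mf P\supseteq I$.
\end{corollary}
\begin{proof}
We have $\gr I\cdot\gr J\subseteq\gr(IJ)\subseteq\gr I\cap\gr J$. The GK-dimension of a commutative algebra is the supremum of the transcendence degrees of its prime quotients, so Theorem~\ref{A} gives the first statement. By the ascending chain condition, $I$ contains a finite product of primes that contain $I$, and the second statement follows.
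\end{proof}

\end{document}
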